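# On area rigidity and the asymptotic Plateau problem in negative curvature.

Claude

*Autonomous unpublished manuscript*

**Abstract:** We show that the least areas of essential surfaces do not determine a negatively curved metric on a closed 3-manifold, even locally, and do not determine its volume. The reason is that any negatively curved geodesic ball can be placed inside a larger negatively curved ball in such a way that no area-minimising surface of the larger ball reaches it. We also show that the asymptotic Plateau problem for area-minimising surfaces in Cartan–Hadamard manifolds can fail for every Jordan curve at once when either of the two curvature bounds is removed.

## 1 - Introduction.

**1.1 - The marked area spectrum.** Let $M$ be a closed, oriented, hyperbolic 3-manifold. By an **essential surface** in $M$ we mean a $\pi_1$-injective immersion of a closed, oriented surface of genus at least $2$. Such surfaces are abundant by the work [20] of Kahn–Marković. The **marked area spectrum** of a riemannian metric $g$ over $M$ is the function which associates to each homotopy class $\Pi$ of essential surfaces the number

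$$\mathrm{MAS}_g(\Pi):=\inf_{\Sigma\in\Pi}\mathrm{Area}_g(\Sigma).\tag{1.1}$$

This is the 2-dimensional counterpart of the marked length spectrum, which Burns–Katok [9] conjectured to determine a negatively curved metric up to isometry. Their conjecture was proven for surfaces by Otal [27] and Croke [13], and for sufficiently close metrics in every dimension by Guillarmou–Lefeuvre [18].

The corresponding question for areas goes back to Gromov's programme [17] of treating minimal surfaces as a higher-dimensional geodesic flow, and the evidence has so far been favourable. It follows from the work [10] of Calegari–Marques–Neves that (1.1) characterises the hyperbolic metric amongst those of sectional curvature at most $-1$. Alvarez–Lowe–Smith prove analogous results for surfaces of constant extrinsic curvature in [3] and [4], and Lowe–Marques–Neves prove area rigidity for products of surfaces in [25]. However, as Alvarez–Lefeuvre–Lowe–Smith point out in [2], the known results for closed hyperbolic 3-manifolds all compare a metric with the hyperbolic one. We show that, for general negatively curved metrics, rigidity is false.

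**Theorem 1.1.1, Non-rigidity**

*Let $B$ be a closed geodesic ball in a negatively curved, 3-dimensional Cartan–Hadamard manifold. There exists $\rho>0$ such that every closed, oriented, hyperbolic 3-manifold $M$ containing an embedded closed ball of radius $\rho$ carries a negatively curved metric $g$ which is hyperbolic outside this ball, which contains an isometric copy of $B$, and which has the following properties.*

*(1) For every metric in some $C^\infty$ neighbourhood of $g$, no essential surface of least area in its homotopy class meets $B$.*

*(2) All negatively curved metrics which coincide with $g$ outside $B$ have the same marked area spectrum.*

**Corollary 1.1.2**

*Every closed hyperbolic 3-manifold has a finite cover carrying a non-empty open set of negatively curved metrics, each of which lies in a smooth path of negatively curved metrics with constant marked area spectrum and strictly increasing volume.*

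**Remark 1.1.1.** The proofs are given in Section 4.1. The corollary rules out local and generic rigidity as well as global rigidity.

These results should be compared with the theory of $k$-surfaces, that is, convex surfaces of constant extrinsic curvature. Completing the work [22] of Labourie, Smith solved in [32] the asymptotic Plateau problem for $k$-surfaces in every Cartan–Hadamard manifold of pinched negative curvature, and deduced that the lamination they form does not depend on the metric. By [3], there is then a $k$-surface tangent to every plane. Gromov obtained a similar picture for minimal surfaces when the metric is close to being hyperbolic, and Lowe showed in [24] that his foliation of the Grassmann bundle does not survive for all negatively curved metrics. Theorem 1.1.1 shows that least area surfaces can miss an open subset of the manifold itself.

Regions which no minimising surface enters are known in holography as shadows, where they arise from black holes, dense stars and conical deficits (see [16]). Our shadows occur in negatively curved balls foliated by convex spheres. In particular, such balls need not be determined by the least areas spanned by curves in their boundaries (Corollary 4.1.1). Positive results for this inverse problem, with further hypotheses or different data, are proven in [1], [2] and [11].

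**1.2 - The asymptotic Plateau problem.** Let $X$ be a Cartan–Hadamard manifold with ideal boundary $\partial_\infty X$. The classical asymptotic Plateau problem asks for a complete, area-minimising variety in $X$ whose set of accumulation points in $\partial_\infty X$ is a given submanifold. It was solved by Anderson [6] in hyperbolic space and by Bangert–Lang [7] in pinched negative curvature. Lang [23], Casteras–Holopainen–Ripoll [12] and Ripoll–Tomi [28] have relaxed the pinching in various ways. We show that neither curvature bound suffices on its own.

**Theorem 1.2.1, Non-existence in bounded curvature**

*There exists a 3-dimensional Cartan–Hadamard manifold, with sectional curvature in $[-1,0[$ tending to zero at infinity, which contains no properly embedded least area plane, and no non-zero area-minimising 2-cycle with coefficients in $\mathbb{Z}$ or $\mathbb{Z}_2$.*

Here cycles are locally finite, and minimisation is with respect to compactly supported variations. No condition at infinity is imposed.

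For the other bound, we need not suppose that area is minimised. We define a **minimal variety** in a $(d+1)$-dimensional manifold to be the support of a non-zero stationary varifold of dimension between $2$ and $d$. This includes all properly immersed minimal submanifolds without boundary and all area-minimising cycles of these dimensions.

**Theorem 1.2.2, Non-existence in curvature at most $-1$**

*For all $d\geqslant2$, there exists a $(d+1)$-dimensional Cartan–Hadamard manifold $X$ of sectional curvature bounded above by $-1$ in which every minimal variety accumulates on the whole of $\partial_\infty X$. In particular, no proper closed subset of $\partial_\infty X$ is the ideal boundary of a minimal variety.*

**Remark 1.2.1.** We prove these two theorems in Sections 4.2 and 5.3 respectively.

The closest precedents of Theorem 1.2.2 are the counterexamples of Ancona [5] and Borbély [8] to the asymptotic Dirichlet problem for harmonic functions, which Holopainen–Ripoll extended in [19] to the minimal graph equation. We borrow from these papers the use of a warped product over the hyperbolic plane.

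**1.3 - Summary and open problems.** The contents of the remaining chapters are as follows.

**Chapter 2:** We extend a negatively curved convex ball, across an arbitrarily thin shell, by an almost conical end over any prescribed round metric $\sigma$ of its boundary.

**Chapter 3:** We construct shadows. A long cone forces every minimising surface to arrive at the shell along a curve of $\sigma$-length at most $5\pi$. Using a mixing diffeomorphism, we choose $\sigma$ so that each side of any such curve is evenly spread over the boundary of the ball. It is then cheaper for the surface to close up along this boundary than to enter the ball.

**Chapter 4:** We prove Theorem 1.1.1 by inserting a shadow into a large hyperbolic ball, in the manner of Farrell–Jones [14], and we prove Theorem 1.2.1 by nesting shadows.

**Chapter 5:** We combine the shells of Chapter 2 with explicit barriers to prove Theorem 1.2.2.

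Our work leaves the following questions open.

(1) Does the marked area spectrum of $k$-surfaces determine the metric? Since $k$-surfaces have no shadows, our construction says nothing about this.

(2) Is (1.1) locally rigid near the hyperbolic metric? Is the finite cover in Corollary 1.1.2 necessary?

(3) Do shadows exist in negative curvature in higher dimensions? Our proof uses the fact that the only closed geodesics of the round 2-sphere are the great circles.

## 2 - Extending convex balls.

**2.1 - Curvature in normal coordinates.** Let $S$ denote the $d$-dimensional sphere, where $d\geqslant2$. We call a metric over $S$ **round** whenever it has constant curvature equal to $1$. The pull-back of a round metric through any diffeomorphism is thus also round.

Given a metric $g$, let $\mathcal{R}_g$ denote its curvature tensor, viewed as a quadratic form over bivectors, with the sign for which $\mathcal{R}_g(\xi\wedge\nu)=-\mathrm{sect}(\xi,\nu)\|\xi\wedge\nu\|^2$. Given a symmetric bilinear form $b$, let $\wedge^2b$ denote the form that it induces over bivectors. Thus $g$ has sectional curvature at most $-k$ if and only if $\mathcal{R}_g-k\wedge^2g$ is non-negative over decomposable bivectors.

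Consider a metric $g=dt^2+h_t$ over the product of $S$ with an interval. Its levels have second fundamental form $\mathrm{II}=h_t'/2$. By the Riccati, Codazzi and Gauss equations, with respect to the splitting $(\partial_t\wedge TS)\oplus\wedge^2TS$,

$$\mathcal{R}_g=\begin{pmatrix}Q&C\\C^t&G\end{pmatrix},\qquad Q=\tfrac12h_t''-\tfrac14h_t'h_t^{-1}h_t',\qquad G=\wedge^2\mathrm{II}+\mathcal{R}_{h_t},\tag{2.1}$$

where $C$ is, up to sign, the covariant exterior derivative of $\mathrm{II}$ with respect to $h_t$. Completing the square yields

$$Q(\xi,\xi)=\min_{\nu\in TS}\big(\tfrac12h_t''(\xi,\xi)-h_t'(\xi,\nu)+h_t(\nu,\nu)\big).\tag{2.2}$$

When $h_t=u(t)^2\sigma$, with $\sigma$ round, the sectional curvatures lie between

$$-\frac{u''}{u}\qquad\text{and}\qquad-\frac{(u')^2-1}{u^2}.\tag{2.3}$$

**2.2 - Thin shells.** We fix three smooth functions over $\mathbb{R}$. Let $\chi$ be non-increasing, equal to $1$ over $]-\infty,1]$, and equal to $0$ over $[2,\infty[$. Let $V$ be convex, zero over $]-\infty,0]$, and positive over $]0,\infty[$. Let $U$ be equal to $e^sV(s)$ for $s\leqslant3$, and extend it so that $U''>0$ over $]0,\infty[$ and $U''(s)=e^{-s}$ for large $s$. Observe that

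$$U''\geqslant U'\geqslant U\qquad\text{over }[0,3].\tag{2.4}$$

We define a **collar** to be a smooth family $(h_t)_{t\in[-1,1]}$ of metrics over $S$ such that $h_t'>0$. Given a collar, a round metric $\sigma$, and numbers $\lambda>0$ and $0<\epsilon<1/3$, we define, for $t\geqslant-1$,

$$u(t):=\lambda U(t/\epsilon),\qquad\hat h_t:=\chi(t/\epsilon)h_t+u(t)^2\sigma,\qquad\hat g:=dt^2+\hat h_t.\tag{2.5}$$

The metric $\hat g$ is equal to $g:=dt^2+h_t$ for $t\leqslant0$, and to $dt^2+u^2\sigma$ for $t\geqslant2\epsilon$. It is asymptotically conical, in the sense that $u'$ increases to a finite limit $R$ and

$$\lim_{\tau\to\infty}\tau^{-1}u(\tau r)=Rr\qquad\text{in }C^\infty_{\mathrm{loc}}(]0,\infty[).\tag{2.6}$$

**Lemma 2.2.1**

*For every collar and every round metric $\sigma$, there exist $\lambda,\epsilon_0>0$ such that, for all $\epsilon<\epsilon_0$,*

*(1) $\hat h_t'>0$ for all $t$;*

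*(2) for all $k\in[0,1]$, if $g$ has sectional curvature at most $-k$, then so too does $\hat g$ over $S\times[-1,3\epsilon]$; and*

*(3) $\hat g$ has negative sectional curvature over $S\times[2\epsilon,\infty[$.*

*The same $\lambda$ and $\epsilon_0$ serve for all collars in a $C^\infty$ neighbourhood of the given one.*

**Proof:** Suppose first that $s:=t/\epsilon\in[1,3]$. As $\epsilon$ tends to zero, the family $(\hat h_{\epsilon s})_{s\in[1,3]}$ converges smoothly to $m_s:=\chi(s)h_0+\lambda^2U(s)^2\sigma$. The forms $\mathrm{II}$ and $Q$ of the family $U^2\sigma$ are $UU'\sigma$ and $UU''\sigma$, which are positive-definite. This condition is open and invariant under multiplication by constants. We may therefore fix $\lambda$ so large that it also holds for $(m_s)$. By (2.1), the diagonal blocks of $\mathcal{R}_{\hat g}$ are then bounded below by a positive multiple of $\epsilon^{-2}$, whilst its off-diagonal block is $O(\epsilon^{-1})$. For small $\epsilon$, it follows that $\hat h_t'>0$ and that the sectional curvature is less than $-1$ over this region. Since $u''>0$, (3) now follows from (2.3).

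Suppose now that $t\in[0,\epsilon]$, and denote $p:=uu'$. By (2.4),

$$u^2\leqslant\epsilon p\qquad\text{and}\qquad uu''\geqslant p/\epsilon.$$

We measure all tensors with respect to $\sigma$, and all constants below are independent of $\epsilon$. Since $u\leqslant\lambda U(1)$, the metrics $\hat h_t=h_t+u^2\sigma$ range over a fixed compact family. Their connections and curvature tensors thus differ from those of $h_t$ by $O(u^2)$, and likewise $\wedge^2\hat g-\wedge^2g=O(u^2)$. The new second fundamental form is $\mathrm{II}+p\sigma$, which proves (1).

Adding $u^2\sigma$ to $h_t$ increases the expression minimised in (2.2) by $uu''\|\xi\|^2+\|u'\xi-u\nu\|^2$. Hence $\hat Q\geqslant Q+(p/\epsilon)\sigma$. Next, $\hat C-C=O(u^2+p)=O(p)$. Finally, diagonalising $\mathrm{II}$ shows that $\wedge^2(\mathrm{II}+p\sigma)\geqslant\wedge^2\mathrm{II}+cp\wedge^2\sigma$, where $c>0$ is a lower bound for its eigenvalues. Consequently,

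$$(\mathcal{R}_{\hat g}-k\wedge^2\hat g)-(\mathcal{R}_g-k\wedge^2g)\geqslant p\begin{pmatrix}\epsilon^{-1}-O(\epsilon)&O(1)\\O(1)&c-O(\epsilon)\end{pmatrix}.$$

The right-hand side is non-negative for small $\epsilon$, and (2) follows. All constants depend only on lower bounds for $h_t$ and $h_t'$ and on upper bounds for finitely many derivatives of the collar, which proves the last assertion. $\square$

**2.3 - Returning to constant curvature.** Rotationally symmetric metrics can be made hyperbolic near infinity as follows.

**Lemma 2.3.1**

*Let $\sigma$ be round, and suppose that $u'>0$ and that $dt^2+u^2\sigma$ has negative sectional curvature over $S\times[t_1,t_2]$. Let $\kappa\geqslant1$ be such that $(u')^2\leqslant1+\kappa^2u^2$. There exists a function $v$ over $[t_1,\infty[$, equal to $u$ near $t_1$, and equal to a translate of $\kappa^{-1}\sinh(\kappa t)$ for large $t$, such that $dt^2+v^2\sigma$ has negative sectional curvature. If the first metric has sectional curvature at most $-1$, then so too does the second.*

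**Proof:** Write $(u')^2=1+q(u)$, so that $u''=q'(u)/2$. By (2.3), the curvature is negative if and only if $q,q'>0$, and it is at most $-1$ if and only if $q(r)\geqslant r^2$ and $q'(r)\geqslant2r$. Let $\zeta$ be a smooth, non-decreasing function, equal to $0$ near $u(t_1)$ and to $1$ near and beyond $u(t_2)$. Since $q(r)\leqslant\kappa^2r^2$, each pair of inequalities is inherited by $\tilde q(r):=(1-\zeta(r))q(r)+\zeta(r)\kappa^2r^2$. The solution of $v'=\sqrt{1+\tilde q(v)}$ with $v(t_1)=u(t_1)$ has the required properties. $\square$

## 3 - Shadows.

**3.1 - Minimisers.** In this chapter and the next, $d=2$. By a **convex ball** we mean a riemannian manifold isometric to a compact, convex domain in a 3-dimensional Cartan–Hadamard manifold whose boundary is smooth with positive-definite second fundamental form.

Let $O$ be either a 3-dimensional Cartan–Hadamard manifold or the interior of a convex ball. A **minimiser** in $O$ is a non-empty, connected, properly embedded, smooth surface $\Sigma$ without boundary which is of one of the following two types.

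(I) $\Sigma$ is a plane, and every smooth, compact disk in $\Sigma$ has least area amongst Lipschitz disks in $O$ with the same boundary.

(II) Every smooth, compact subsurface of $\Sigma$ has least area amongst Lipschitz chains mod $2$ in $O$ with the same boundary.

Minimisers separate $O$, and are therefore two-sided, stable minimal surfaces. We say that a compact subset of the interior of a convex ball $N$ is **hidden** in $N$ whenever it meets no minimiser in the interior of $N$.

**Lemma 3.1.1**

*Let $\Sigma$ be a minimiser in $O$ and let $N\subseteq O$ be a convex ball.*

*(1) Every component of $\Sigma\cap\mathrm{Int}(N)$ is a minimiser in $\mathrm{Int}(N)$ of the same type.*

*(2) If $\partial N$ is transverse to $\Sigma$, then every component $D$ of $\Sigma\cap N$ has non-empty boundary, divides $N$ into two pieces, and has area at most $\mathrm{Area}(\partial N)/2$. In type I, $D$ is a disk.*

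**Proof:** A compact minimal surface in a Cartan–Hadamard manifold has non-empty boundary and lies in the convex hull of this boundary. In type I, the disk bounded in $\Sigma$ by a simple closed curve of $\Sigma\cap\mathrm{Int}(N)$ therefore lies in $\mathrm{Int}(N)$, so that all components are simply connected. The minimising property is inherited by subsurfaces, and $D$ separates because $N$ is a ball. Finally, $\partial D$ bounds mod $2$ two complementary regions of $\partial N$, which are disks in type I. Comparing $D$ with the smaller one yields the area bound. $\square$

We will use the following standard consequence of Schoen's curvature estimate [29]. Given smoothly converging metrics over a 3-manifold, every sequence of properly embedded, two-sided, stable minimal surfaces with locally bounded areas subconverges smoothly, with locally finite multiplicity, to a properly embedded minimal surface. For pieces of minimisers of type II, the multiplicity is $1$, since two nearby parallel disks could otherwise be replaced by a thin annulus.

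**Lemma 3.1.2**

*Let $(N,g)$ be a convex ball, let $N'\subseteq\mathrm{Int}(N)$ be another, and let $K$ be hidden in $N'$. If $(N,g')$ is a convex ball and $g'$ is sufficiently close to $g$ in the $C^\infty$ topology, then $K$ is hidden in $(N,g')$.*

**Proof:** Otherwise, there exist metrics $g_m$ converging to $g$ and $g_m$-minimisers $\Sigma_m$, all of the same type, passing through points $x_m\in K$ which converge to some $x$. Choose a convex ball $N_1\subseteq\mathrm{Int}(N)$ containing $N'$ in its interior. By Lemma 3.1.1, applied to slightly larger balls, the components of $\Sigma_m\cap\mathrm{Int}(N_1)$ containing $x_m$ have bounded areas. They thus subconverge to a minimal surface $\Sigma_\infty$ containing $x$.

Choose a convex ball $N_2\subseteq\mathrm{Int}(N_1)$, containing $N'$ in its interior, with boundary transverse to $\Sigma_\infty$. Let $D$ and $D_m$ denote the components of $\Sigma_\infty\cap N_2$ and $\Sigma_m\cap N_2$ containing $x$ and $x_m$ respectively. Since $D$ is two-sided and $D_m$ is connected and embedded, $D_m$ converges to $D$ with a single sheet. Any competitor in $N_2$ of smaller area than $D$ would yield, upon adding thin annuli in $\partial N_2$, a competitor of smaller area than $D_m$. The interior of $D$ is therefore a minimiser in $\mathrm{Int}(N_2)$ containing $x$. By Lemma 3.1.1, $K$ is not hidden in $N'$, which is a contradiction. $\square$

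**3.2 - Conical ends.** We say that a Cartan–Hadamard manifold $X$ **has end** $\hat g$ whenever it is obtained by attaching $(S\times[-1,\infty[,\hat g)$ to a compact ball, where $\hat g$ is as in Lemma 2.2.1. For $b\geqslant-1$, we then denote by $X_b$ the convex ball bounded by $S\times\{b\}$. We call $b$ a **regular value** of a surface whenever $\partial X_b$ is transverse to it. We identify each level with $S$, so that curves in the levels have a well-defined $\sigma$-length.

Let $D\subseteq X_b$ be a compact minimal surface meeting $\partial X_b$ transversally along its boundary, and let $\nabla$ denote its gradient operator. For every regular value $s\in[2\epsilon,b]$, denote

$$\Theta(s):=\frac{1}{u(s)}\int_{D\cap\partial X_s}\|\nabla t\|.\tag{3.1}$$

This is at most the $\sigma$-length of $D\cap\partial X_s$. For $t\geqslant2\epsilon$, the ambient hessian of $t$ is $(u'/u)(\hat g-dt^2)$. The divergence of $u^{-1}\partial_t$ along $D$ is therefore $2u'u^{-2}(1-\|\nabla t\|^2)$, so that, by minimality,

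$$\Theta(s_2)-\Theta(s_1)=\int_{D\cap\{s_1\leqslant t\leqslant s_2\}}\frac{2u'}{u^2}\big(1-\|\nabla t\|^2\big).\tag{3.2}$$

In particular, $\Theta$ is non-decreasing. We now apply the standard blow-down argument.

**Lemma 3.2.1**

*There exists $T>3\epsilon$, depending only on $u$, with the following property. If $X$ has end $\hat g$, if $\Sigma$ is a minimiser in $\mathrm{Int}(X_T)$, and if $x\in\Sigma\cap X_0$, then, for some regular value $b\in\,]3\epsilon,T[$, the component of $\Sigma\cap X_b$ containing $x$ has boundary of $\sigma$-length at most $3\pi$.*

**Proof:** Suppose that there are counterexamples $(\Sigma_m,x_m)$ with $T_m$ tending to infinity. The ambient manifolds may vary, but their regions $\{t\geqslant2\epsilon\}$ are all isometric. Choose regular values $s_m\in[T_m/2,T_m[$, let $D_m$ denote the component of $\Sigma_m\cap X_{s_m}$ containing $x_m$, and let $\Theta_m$ denote the corresponding function (3.1). By the coarea formula and Lemma 3.1.1,

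$$\int_{s_m/2}^{s_m}u\,\Theta_m\,dt\leqslant\mathrm{Area}(D_m)\leqslant2\pi u(s_m)^2.$$

By (2.6) and monotonicity, $\Theta_m$ is thus bounded over $[2\epsilon,s_m/2]$ by a constant independent of $m$. The integral (3.2) over this range is bounded by the same constant.

Divide $[\sqrt{s_m},s_m/2]$ into intervals of equal logarithmic length, in such a manner that both their number and this length tend to infinity. We obtain $\tau_m,L_m\to\infty$ such that the integral (3.2) over $[\tau_m/L_m,L_m\tau_m]$ tends to zero. For each fixed $L$, over $D_m\cap\{\tau_m/L\leqslant t\leqslant L\tau_m\}$, the integral of $\|\nabla t\|^2$ is then $O(\tau_m^2)$, by the bound on $\Theta_m$, and that of $1-\|\nabla t\|^2$ is $o(\tau_m^2)$.

Rescale distances by $1/\tau_m$. The metrics converge to the cone $dr^2+R^2r^2\sigma$ over $S\times]0,\infty[$, and the surfaces have locally bounded areas. They therefore subconverge smoothly to a properly embedded minimal surface over which $\|\nabla r\|=1$. This limit is non-empty, since $D_m$ joins $x_m$ to $\partial X_{s_m}$. It is thus the cone over a compact, embedded curve in $S$, and, by minimality, every component of this curve is a great circle of $\sigma$. Since any two great circles meet, there is only one.

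Choose regular values $b_m$ of $\Sigma_m$ with $b_m/\tau_m\to1$. For large $m$, every component of $D_m\cap\partial X_{b_m}$ is embedded and covers this great circle under normal projection. It is therefore a graph over the circle, of $\sigma$-length less than $3\pi$. In type II, there is only one such component. In type I, the component of $\Sigma_m\cap X_{b_m}$ containing $x_m$ is a disk, and so is bounded by only one of them. In either case, $\Sigma_m$ is not a counterexample. $\square$

We now carry this bound down to the shell. It is essential that the resulting constant does not depend on $\sigma$, $\lambda$ or $\epsilon$.

**Lemma 3.2.2**

*Under the hypotheses of Lemma 3.2.1, for some regular value $t_1\in[2\epsilon,3\epsilon]$, the component of $\Sigma\cap X_{t_1}$ containing $x$ has boundary of $\sigma$-length at most $5\pi$.*

**Proof:** Let $D$ be the component given by Lemma 3.2.1, and denote $D':=D\cap\{2\epsilon\leqslant t\leqslant3\epsilon\}$. Both $\Theta$ and the integral (3.2) are bounded by $3\pi$. By (2.4), $u\leqslant\epsilon u'$ over $D'$. The coarea formula thus yields

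$$\int_{2\epsilon}^{3\epsilon}\mathrm{Length}_\sigma(D\cap\partial X_s)\,ds=\int_{D'}\frac{\|\nabla t\|}{u}\leqslant\int_{D'}\frac{\|\nabla t\|^2}{u}+\frac\epsilon2\int_{D'}\frac{2u'}{u^2}\big(1-\|\nabla t\|^2\big)\leqslant3\pi\epsilon+\frac{3\pi\epsilon}{2}.$$

This is less than $5\pi\epsilon$, and we conclude by Sard's theorem. $\square$

**3.3 - Mixing.** By a **region** of $S$ we mean an open subset with smooth boundary. It may be empty, disconnected, or the whole of $S$.

**Lemma 3.3.1**

*Let $h$ be a metric over $S$, with normalised area measure $\mu$. For all $P,\eta>0$, there exists a round metric $\sigma$ such that, for all regions $A$ and $\Omega$ with $\mathrm{Length}_h(\partial A)\leqslant P$ and $\mathrm{Length}_\sigma(\partial\Omega)\leqslant P$,*

$$|\mu(A\cap\Omega)-\mu(A)\mu(\Omega)|\leqslant\eta.\tag{3.3}$$

**Proof:** Katok shows in [21] that every smooth, positive probability measure over a compact, connected surface is preserved by a smooth diffeomorphism which is Bernoulli, and therefore mixing. Let $f$ be such a diffeomorphism of $(S,\mu)$. The bilinear forms

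$$(\phi,\psi)\mapsto\int\phi\,(\psi\circ f^m)\,d\mu-\int\phi\,d\mu\int\psi\,d\mu$$

are uniformly bounded over $L^2(\mu)$ and tend pointwise to zero. They thus tend to zero uniformly over compact sets.

Let $\sigma_0$ be any round metric. By the compactness theorem for functions of bounded variation, the indicator functions of regions whose boundaries have $h$-length or $\sigma_0$-length at most $P$ form a relatively compact subset of $L^1(\mu)$, and hence of $L^2(\mu)$. Now let $\sigma:=(f^m)^*\sigma_0$. The $\sigma$-length of $\partial\Omega$ is the $\sigma_0$-length of $\partial f^m(\Omega)$, and $1_\Omega=1_{f^m(\Omega)}\circ f^m$. It follows that (3.3) holds when $m$ is large. $\square$

**3.4 - Hiding a ball.** We can now prove the main result of this chapter.

**Theorem 3.4.1, Existence of shadows**

*For every collar over the 2-sphere, there exist $\sigma$, $\lambda$, $\epsilon$, $T$ and a $C^\infty$ neighbourhood $\mathcal{U}$ of this collar with the following property. For every collar in $\mathcal{U}$, the conclusions of Lemma 2.2.1 hold, and, in every Cartan–Hadamard manifold $X$ with end $\hat g$, the ball $X_{-1}$ is hidden in $X_T$.*

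**Proof:** Let $h$ denote the metric of the given collar at $t=0$, let $a$ denote its area, and let $\mu$ denote its normalised area measure. We choose the constants in the following order.

(a) Choose $0<\eta<\min(1/4,\pi/(16a))$.

(b) Choose $0<\delta<1/2$ and $\mathcal{U}$ such that $(1-\eta)h\leqslant h_t\leqslant(1+\eta)h$ for every collar in $\mathcal{U}$ and all $t\in[-\delta,0]$.

(c) Let $\sigma$ be given by Lemma 3.3.1 with $P:=\max(5\pi,2a/\delta)$.

(d) Upon reducing $\mathcal{U}$, let $\lambda$ and $\epsilon_0$ be given by Lemma 2.2.1. Choose $\epsilon<\epsilon_0$ such that $15\pi\lambda U(3)\epsilon\leqslant\eta a$.

(e) Let $T$ be given by Lemma 3.2.1.

Suppose that some minimiser $\Sigma$ in $\mathrm{Int}(X_T)$ contains a point $x$ of $X_{-1}$. Let $t_1$ be as in Lemma 3.2.2, and let $D$ denote the component of $\Sigma\cap X_{t_1}$ containing $x$. Let $E$ be one of the two components of $X_{t_1}\setminus D$, and denote

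$$\Omega:=\{y\in S\mid(y,t_1)\in E\},\qquad\omega:=\min(\mu(\Omega),1-\mu(\Omega)).$$

Thus $\partial D=\partial\Omega\times\{t_1\}$ and $\mathrm{Length}_\sigma(\partial\Omega)\leqslant5\pi$.

We first bound the area of $D$ from above. For $t\leqslant t_1$, we have $\hat h_t\leqslant\hat h_{3\epsilon}=\lambda^2U(3)^2\sigma$. By (d), the cylinder $\partial\Omega\times[0,t_1]$ therefore has area at most $\eta a$. Closing this cylinder in $S\times\{0\}$ with either $\Omega$ or its complement yields a competitor for $D$. In type I, $\partial\Omega$ is a single Jordan curve, so that both competitors are disks. Hence

$$\mathrm{Area}(D)\leqslant\eta a+(1+\eta)a\omega<a.\tag{3.4}$$

We now show that almost all of this area is spent near the shell. By (3.4) and the coarea formula, there exists a regular value $t_2\in[-\delta,0]$ such that $D\cap\partial X_{t_2}$ has length at most $a/\delta$. By (b), the boundary of the region

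$$A:=\{y\in S\mid(y,t_2)\in E\}$$

has $h$-length at most $2a/\delta$. By (3.3), the symmetric difference of $A$ and $\Omega$ thus satisfies

$$\mu(A\,\triangle\,\Omega)\geqslant\mu(A)(1-\mu(\Omega))+(1-\mu(A))\mu(\Omega)-2\eta\geqslant\omega-2\eta.$$

For all $y\in A\,\triangle\,\Omega$, the segment $\{y\}\times[t_2,t_1]$ has exactly one end point in $E$, and so meets $D$. Furthermore, since $\hat h_t$ is increasing, the projection from $S\times[t_2,t_1]$ onto $(S,(1-\eta)h)$ is 1-Lipschitz. It follows that

$$\mathrm{Area}(D\setminus X_{t_2})\geqslant(1-\eta)a(\omega-2\eta).\tag{3.5}$$

Subtracting (3.5) from (3.4), and using $\omega\leqslant1/2$, we obtain

$$\mathrm{Area}(D\cap X_{t_2})\leqslant4\eta a<\pi/4.$$

However, $X_{t_2}$ contains the ball of radius $1/2$ about $x$, and this ball does not meet $\partial D$. By the monotonicity formula for minimal surfaces in non-positive curvature, its intersection with $D$ has area at least $\pi/4$. This contradiction proves the theorem. $\square$

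## 4 - Isospectrality and non-existence of minimisers.

**4.1 - Closed manifolds.** We use the following results of Schoen–Yau [30] and Freedman–Hass–Scott (Sections 1 to 3 of [15]). For any metric over a closed, oriented, hyperbolic 3-manifold, every homotopy class of essential surfaces contains an immersion of least area. Every such immersion lifts to an embedding into the covering space determined by its fundamental group, and the preimage of this embedded surface in the universal cover is a least area plane, that is, a minimiser of type I.

**Proof of Theorem 1.1.1:** Let $r$ denote the radius of $B$. In polar coordinates, the metrics of the concentric spheres of radius $r+1+t$ form a collar. Theorem 3.4.1 yields a negatively curved Cartan–Hadamard manifold $X$ in which $B=X_{-1}$ is hidden in $X_T$.

Since $u'$ is bounded and $u$ is not, Lemma 2.3.1 applies with $\kappa=1$ over some interval lying beyond $T+1$. This yields a negatively curved ball which contains $X_{T+1}$ and which, near its boundary, is isometric to a hyperbolic ball of some radius $\rho$. We substitute it for the ball of radius $\rho$ in $M$. Since every diffeomorphism of the 2-sphere extends over the 3-ball, the result is diffeomorphic to $M$. Let $g$ denote its metric.

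Let $g'$ be a negatively curved metric which coincides with $g$ outside $B$. Attaching the end $\hat g$ to $(B,g')$ yields a Cartan–Hadamard manifold so that, by Theorem 3.4.1, $B$ is hidden in $(X_T,g')$. If, instead, $g'$ is any metric sufficiently close to $g$, then $B$ is hidden in $(X_{T+1},g')$, by Lemma 3.1.2. In either case, each lift of $B$ to the universal cover of $(M,g')$ is hidden in a convex ball. By Lemma 3.1.1, it meets no least area plane, and so no essential surface of least $g'$-area meets $B$. In particular, this proves (1).

Now let $g'$ be as in (2), and let $\Sigma\in\Pi$ have least $g$-area. Since $\Sigma$ does not meet $B$,

$$\mathrm{MAS}_{g'}(\Pi)\leqslant\mathrm{Area}_{g'}(\Sigma)=\mathrm{Area}_g(\Sigma)=\mathrm{MAS}_g(\Pi).$$

Exchanging the two metrics yields the reverse inequality. $\square$

**Proof of Corollary 1.1.2:** Fix $B$, and let $\rho$ be as in Theorem 1.1.1. By residual finiteness, some oriented finite cover has injectivity radius greater than $\rho$. Let $\mathcal{V}$ be an open neighbourhood of $g$ consisting of negatively curved metrics for which (1) holds. The last step of the preceding proof shows that any two elements of $\mathcal{V}$ which coincide outside $B$ have the same marked area spectrum. Given $g'\in\mathcal{V}$, it thus suffices to take the path $e^{2s\phi}g'$, for small $s$, where $\phi$ is a non-zero, non-negative, smooth function supported in $B$. $\square$

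The same reasoning applies to manifolds with boundary.

**Corollary 4.1.1**

*With $B$ and $X_T$ as above, for every smooth Jordan curve $c$ in $\partial X_T$, the least area of disks in $X_T$ spanning $c$ is the same for all negatively curved metrics which coincide with $g$ outside $B$. The same holds for the least area of surfaces of arbitrary topology.*

**Proof:** Least area disks exist and are properly embedded, by the work [26] of Meeks–Yau. Least area chains mod $2$ exist, and are smoothly embedded in the interior of $X_T$, where they bound sets of least perimeter (see [31]). The components of their interiors are minimisers, and therefore avoid $B$ for each of these metrics. We conclude as before. $\square$

**4.2 - Nested shadows.** We now use the fact that the constants of Theorem 3.4.1 are locally uniform in the collar.

**Proof of Theorem 1.2.1:** We construct by induction complete, negatively curved metrics $g_j$ over $\mathbb{R}^3$, all having the radial coordinate $r$ as distance to the origin. For large $r$, each will have the form $dr^2+u_j(r)^2\sigma_j$, where $\sigma_j$ is round and $u_j$ satisfies (2.6) for some $R_j$. We obtain $g_1$ by applying Lemma 2.2.1 to a hyperbolic ball, and then rescaling so that the curvature is at least $-1$.

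Suppose that $g_j$ has been constructed. Upon writing $r=\tau(2+t)$, the metric $\tau^{-2}g_j$ defines, for large $\tau$, the collar

$$h_t^\tau:=\tau^{-2}u_j(\tau(2+t))^2\sigma_j.$$

As $\tau$ tends to infinity, this converges smoothly to the collar $R_j^2(2+t)^2\sigma_j$. Let $\sigma$, $\lambda$, $\epsilon$, $T_j$ and $\mathcal{U}$ be given by Theorem 3.4.1 for this limit. For large $\tau$, the collar $h^\tau$ lies in $\mathcal{U}$. We replace $g_j$ over $\{r\geqslant\tau\}$ by the corresponding metric $\tau^2\hat g$, and we denote the result by $g_{j+1}$.

The metric $g_{j+1}$ is negatively curved, it coincides with $g_j$ over $\{r\leqslant2\tau\}$, and it hides $\{r\leqslant\tau\}$ in $\{r\leqslant(2+T_j)\tau\}$. The curvature of $\hat g$ is bounded independently of $\tau$, since $\hat g$ converges smoothly over $\{t\leqslant2\epsilon\}$, and is given by (2.3) elsewhere. The curvature of $g_{j+1}$ over $\{r\geqslant\tau\}$ is therefore $O(\tau^{-2})$. We choose $\tau=\tau_j$ so large that this curvature is at least $-1/j$ and, when $j>1$, that $\tau_j>(2+T_{j-1})\tau_{j-1}$.

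The sequence $(g_j)$ is eventually constant over every compact set. Its limit is a complete metric with sectional curvature in $[-1,0[$ tending to zero at infinity, for which every compact set is hidden in some convex ball. By Lemma 3.1.1, it has no minimisers of either type. Finally, a non-zero area-minimising 2-cycle with coefficients in $\mathbb{Z}$ or $\mathbb{Z}_2$ is a sum of boundaries of sets of least perimeter, and these boundaries are smooth (see Sections 27 and 37 of [31]). Their components would be minimisers of type II, so no such cycle exists. $\square$

## 5 - Curvature unbounded below.

**5.1 - Warped products.** We now allow any $d\geqslant2$. We use the Klein model of hyperbolic space, that is, the open unit ball of $\mathbb{R}\times\mathbb{R}^d$, with coordinates $z=(x,y)$. We denote $\varrho:=1-|z|^2$, and we write $D^2$ for the euclidean hessian. The dual of the hyperbolic metric is $\varrho(\delta_{ij}-z_iz_j)$. Let $\langle\cdot,\cdot\rangle$ denote this dual metric divided by $\varrho$, so that

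$$\langle dx,dx\rangle=1-x^2,\qquad\langle dx,d\varrho\rangle=-2x\varrho,\qquad\langle d\varrho,d\varrho\rangle=4\varrho(1-\varrho).\tag{5.1}$$

We call a function **invariant** whenever it only depends on $x$ and $|y|$. Away from the axis $\{y=0\}$, the hyperbolic metric is the warped product $g_{\mathbb{H}^2}+f_0^2g_{\mathbb{S}^{d-1}}$ over the half-plane with coordinates $(x,|y|)$, where $f_0:=|y|/\sqrt\varrho$.

Let $\psi$ be a smooth, invariant function over the closed unit ball which is negative along the axis and satisfies $D^2\psi>0$. With $V$ as in Section 2.2, for $\Gamma>0$, we define

$$\Phi(s):=\Gamma e^{\Gamma s}V(s),\qquad F:=\frac{\Phi\circ\psi}{\sqrt\varrho},\qquad f:=f_0+F,\qquad g_\Gamma:=g_{\mathbb{H}^2}+f^2g_{\mathbb{S}^{d-1}}.\tag{5.2}$$

This metric is hyperbolic over $\{\psi\leqslant0\}$, and is thus smooth across the axis. It has the same unit speed geodesic rays leaving the origin as the hyperbolic metric, and the same inner products of differentials of invariant functions.

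**Lemma 5.1.1**

*The metric $g_\Gamma$ has sectional curvature bounded above by $-1$.*

**Proof:** The curvature operator of this warped product is diagonal. Its entries are $-1$, the eigenvalues of $-\mathrm{Hess}(f)/f$ and, when $d\geqslant3$, $(1-\|\nabla f\|^2)/f^2$. Upon extending $f$ to a 1-homogeneous function over Minkowski space, we see that, over the half-plane,

$$\mathrm{Hess}(f)-fg_{\mathbb{H}^2}=\varrho^{-1/2}D^2(\sqrt\varrho f)=\varrho^{-1/2}D^2(\Phi\circ\psi)\geqslant0.$$

In particular, $f''\geqslant f$ along every unit speed geodesic leaving the axis orthogonally. Along these geodesics, $(f')^2-f^2$ is therefore non-decreasing, with initial value $1$. Hence $\|\nabla f\|^2\geqslant1+f^2$, and all entries are at most $-1$. $\square$

We say that a smooth function $w$ is a **barrier** at a point whenever $dw\neq0$ there and the sum of any two or more principal curvatures of its level set is positive. Our sign convention is that the distance to a point has positive principal curvatures. By the maximum principle, in the form proven for varifolds by White in [33], the restriction of $w$ to a minimal variety has no local maximum at any point where $w$ is a barrier.

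**Lemma 5.1.2**

*Let $Z$ be a compact subset of the open unit ball, and let $w$ be a smooth, invariant function such that*

*(1) $dw\neq0$ and $D^2w>0$ over $Z\cap\{\psi\leqslant0\}$; and*

*(2) $\langle d\psi,dw\rangle>0$ over $Z\cap\{\psi\geqslant0\}$.*

*For all sufficiently large $\Gamma$, $w$ is a barrier for $g_\Gamma$ at every point of $Z$.*

**Proof:** Denote $\nu:=\nabla w/\|\nabla w\|$. Away from the axis, the principal curvatures of a level set are the geodesic curvature $k_1$ of its profile curve, which does not depend on $\Gamma$, and $k_2:=\partial_\nu f/f$, which has multiplicity $d-1$. Over $Z\cap\{\psi>0\}$, since $\Phi'\geqslant\Gamma\Phi$ and $\log\sqrt\varrho$ is 1-Lipschitz,

$$k_2=\frac{f_0}{f}\frac{\partial_\nu f_0}{f_0}+\frac Ff\frac{\partial_\nu F}{F},\qquad\frac{\partial_\nu F}{F}\geqslant\Gamma\partial_\nu\psi-1\geqslant c\Gamma-1,\tag{5.3}$$

where $c>0$, by (2) and compactness.

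There exists $s_0>0$ such that $D^2w>0$ over $Z\cap\{\psi\leqslant s_0\}$. Euclidean and hyperbolic convexity coincide in the Klein model, so that the hyperbolic principal curvatures $k_1$ and $\partial_\nu f_0/f_0$ are positive over this set. By (5.3), for large $\Gamma$, the principal curvatures with respect to $g_\Gamma$ are also positive there. Over $Z\cap\{\psi\geqslant s_0\}$, the ratio $F/f$ tends uniformly to $1$. Thus $k_2$ tends uniformly to $+\infty$ there, whilst $k_1$ remains bounded. $\square$

**5.2 - Three barriers.** Let $X$ be a Cartan–Hadamard manifold obtained by attaching the region $\{b_0\leqslant|z|<1\}$ of the Klein model to a compact ball $K$. When $\psi$ is negative over $\{|z|\leqslant b_0\}$, we may replace the hyperbolic metric of this region by $g_\Gamma$.

**Lemma 5.2.1**

*For all sufficiently small $\alpha>0$, there exist $\psi$, $\Gamma$ and $b\in\,]b_0,1[$ such that, after this replacement, every minimal variety which meets $K$ also meets the cap*

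$$W:=\{|z|=b,\ x>1-4\alpha\}.$$

*The same holds for every Cartan–Hadamard metric which coincides with this one over $K\cup\{b_0\leqslant|z|\leqslant b\}$.*

**Proof:** Denote $A:=4/(1-b_0^2)$ and $q:=(-1+3\alpha,0)$. Let $\alpha<1/8$ be so small that $|q|>b_0$ and

$$\cosh(\mathrm{dist}(q,K))>\sqrt{6A}.\tag{5.4}$$

This distance is radial, and is not affected by the replacement. Let $\varphi:[-1,1]\to[-1/2,\infty[$ be a smooth function such that

(a) $\varphi(\pm1)<0$, and $\varphi\leqslant1$ over $[-1,1-4\alpha]$;

(b) $(1-x^2)\varphi'\geqslant3\varphi>0$ over $[-1+\alpha,1-2\alpha]$; and

(c) at every point of $[1-4\alpha,1]$ where $0\leqslant\varphi\leqslant2$, either $\varphi'\geqslant0$ or $\varphi'\leqslant-1/\alpha$.

For example, take $\varphi(x)=e^{n(x-1+4\alpha)}$ over $[-1+\alpha,1-2\alpha]$, for large $n$, and let it fall steeply to $-1/4$ on either side. For $\beta>0$, define

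$$\psi:=\beta\varphi(x)-\varrho.$$

For small $\beta$, $D^2\psi>0$, and $\psi$ is negative along the axis and over $\{\varrho\geqslant\alpha/A\}$. Over $\{\psi\geqslant0\}$, we have $0<\varrho\leqslant\beta\varphi$ so that, by (5.1),

$$\langle d\psi,dx\rangle=\beta(1-x^2)\varphi'+2x\varrho,\qquad\langle d\psi,-d\varrho\rangle=(4+O(\beta))\varrho.\tag{5.5}$$

We will use the functions

$$w_1:=\psi-\beta,\qquad w_2:=\psi+\frac\beta\alpha(x-1+3\alpha),\qquad w_3:=x+1-\alpha-A\varrho+\delta\log\varrho,$$

and the following compact subsets of the annulus $Y:=\{b_0\leqslant|z|\leqslant b\}$:

$$Z_1:=\{w_1\geqslant0\},\qquad Z_2:=\{w_1\leqslant0\leqslant w_2\},\qquad Z_3:=\{w_2\leqslant0\leqslant w_3\}.$$

The constants are chosen in the order $\beta$, $\delta$, $b$, $\Gamma$. We claim that, for small $\beta$, then small $\delta$, and for any $b$, each pair $(Z_i,w_i)$ satisfies the hypotheses of Lemma 5.1.2.

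The functions $w_1$ and $w_2$ have positive-definite euclidean hessians and are negative at the origin. They thus have no critical points in $Z_1$ and $Z_2$ respectively. This proves the claim for $w_1$, and it proves (1) for $w_2$. Over $Z_2\cap\{\psi\geqslant0\}$, we have $x\geqslant1-4\alpha$ and, by (5.5),

$$\langle d\psi,dw_2\rangle=\beta^2(1-x^2)\varphi'(\varphi'+1/\alpha)+(4+O(\beta))\varrho.$$

Where $\varphi\leqslant2$, the first term is non-negative, by (c). Where $\varphi\geqslant2$, we have $\varrho=\beta\varphi-\psi\geqslant\beta$, so that the second term dominates for small $\beta$. This proves the claim for $w_2$. We fix $\beta$, small enough that $w_2$ is also negative over $\{|z|=b_0\}$.

Over $Z_3$, we have $x\geqslant-1+\alpha$ and $A\varrho\leqslant2$. Over $Z_3\cap\{\psi\geqslant0\}$, we also have $x\leqslant1-3\alpha$, so that (b) and (5.5) yield

$$\langle d\psi,dw_3\rangle\geqslant3\beta\varphi-2\varrho-5\delta\geqslant\beta\varphi-5\delta,$$

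which is positive for small $\delta$. Over $Z_3\cap\{\psi\leqslant0\}$, the function $\varrho=\beta\varphi-\psi$ has a positive lower bound independent of $\delta$ and $b$. Indeed, $\varrho\geqslant\beta\varphi$ when $x\leqslant1-2\alpha$, and otherwise $\psi\leqslant-\beta$, so that $\varrho\geqslant\beta/2$. Over this set, $\delta\log\varrho$ is thus $C^2$ small. The remaining part of $w_3$ has euclidean hessian $2A\,\mathrm{Id}$ and gradient of norm at least $2A|z|-1\geqslant1$. This proves the claim.

We fix $\delta$, small enough that also $\delta\log(\alpha/A)\geqslant-\alpha$. We then fix $b$ such that $\delta\log(1-b^2)\leqslant-2$. In particular, the sphere $\{\varrho=\alpha/A\}$ lies in $Y$. Finally, by Lemma 5.1.2, we fix $\Gamma$ such that each $w_i$ is a barrier over $Z_i$.

Let $\Sigma$ be a minimal variety which does not meet $W$. By (a) and the choices of $A$, $\beta$ and $b$, all three functions are non-positive over $\Sigma\cap\partial Y$. Applying the maximum principle successively to $w_1$, $w_2$ and $w_3$, we find that all three are non-positive over $\Sigma\cap Y$.

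Every point $z$ of $\Sigma\cap\{\varrho=\alpha/A\}$ therefore satisfies $x\leqslant-1+3\alpha$. The straight segment from $q$ to $z$ lies outside $K$ and within $\{\varrho\geqslant\alpha/A\}$, where the metric is hyperbolic. Hence

$$\cosh(\mathrm{dist}(q,z))\leqslant\frac{1-q\cdot z}{\sqrt{\varrho(q)\varrho(z)}}\leqslant\sqrt{\frac{\varrho(q)}{\varrho(z)}}\leqslant\sqrt{6A}.$$

In a Cartan–Hadamard manifold, the distance to $q$ is a barrier away from $q$. The same bound thus holds over the whole of the part of $\Sigma$ enclosed by the sphere $\{\varrho=\alpha/A\}$. By (5.4), $\Sigma$ does not meet $K$. $\square$

**5.3 - Iteration.** Thin shells allow us to repeat this construction about a new axis.

**Proof of Theorem 1.2.2:** Let $\sigma$ denote the standard metric of $S$, and let $(p_j)$ be a sequence accumulating on every point of $S$. We construct by induction complete metrics $g_j$ over $\mathbb{R}^{d+1}$, of sectional curvature at most $-1$, all of the form $dr^2+h_r$ in polar coordinates, together with radii $r_j$. Let $g_1$ be the hyperbolic metric, and let $r_1:=2$.

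Given $g_j$ and $r_j$, apply Lemma 2.2.1 with $k=1$ to the collar formed by the spheres of radius $r_j+t$. Then apply Lemma 2.3.1 over $[2\epsilon,3\epsilon]$, with $\kappa$ large. The resulting metric has sectional curvature at most $-1$, and coincides with $g_j$ over $\{r\leqslant r_j\}$. Outside some larger ball $K$, it is $\kappa^{-2}$ times the metric of a region $\{b_0\leqslant|z|<1\}$ of the Klein model, with the same angular coordinates.

Direct the $x$-axis towards $p_j$, and apply Lemma 5.2.1 to the rescaled metric, with $\alpha$ so small that $W$ lies within angle $1/j$ of $p_j$. Scaling back yields $g_{j+1}$, which has sectional curvature at most $-1$, by Lemma 5.1.1. Choose $r_{j+1}>r_j+1$ such that $\{r\leqslant r_{j+1}\}$ contains $W$.

Let $X$ denote $\mathbb{R}^{d+1}$ furnished with the limit of these metrics. This is a Cartan–Hadamard manifold of sectional curvature at most $-1$. Its radial lines are geodesics, and they identify $\partial_\infty X$ with $S$. Any minimal variety in $X$ meets $\{r\leqslant r_j\}$ for all large $j$. By Lemma 5.2.1, it then contains a point at distance at least $r_j$ from the origin whose direction lies within angle $1/j$ of $p_j$. It therefore accumulates on every point of $\partial_\infty X$. $\square$

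## A - Bibliography.

[1] Alexakis S., Balehowsky T., Nachman A., Determining a Riemannian metric from minimal areas, *Adv. Math.*, **366**, (2020), 107025

[2] Alvarez S., Lefeuvre T., Lowe B., Smith G., Foliated Plateau problems, surface Radon transforms, and boundary area rigidity in dimension three, arXiv:2609.29470

[3] Alvarez S., Lowe B., Smith G., Foliated Plateau problems and asymptotic counting of surface subgroups, arXiv:2212.13604

[4] Alvarez S., Lowe B., Smith G., Rigidity of the hyperbolic marked energy spectrum and entropy for $k$-surfaces, *J. Éc. polytech. Math.*, **12**, (2025), 1197–1227

[5] Ancona A., Convexity at infinity and Brownian motion on manifolds with unbounded negative curvature, *Rev. Mat. Iberoam.*, **10**, (1994), 189–220

[6] Anderson M. T., Complete minimal varieties in hyperbolic space, *Invent. Math.*, **69**, (1982), 477–494

[7] Bangert V., Lang U., Trapping quasiminimizing submanifolds in spaces of negative curvature, *Comment. Math. Helv.*, **71**, (1996), 122–143

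[8] Borbély A., The nonsolvability of the Dirichlet problem on negatively curved manifolds, *Diff. Geom. Appl.*, **8**, (1998), 217–237

[9] Burns K., Katok A., Manifolds with non-positive curvature, *Ergodic Theory Dynam. Systems*, **5**, (1985), 307–317

[10] Calegari D., Marques F. C., Neves A., Counting minimal surfaces in negatively curved 3-manifolds, *Duke Math. J.*, **171**, (2022), 1615–1648

[11] Cârstea C., Lassas M., Liimatainen T., Tzou L., Recovering a Riemannian manifold from minimal surface areas, arXiv:2610.13405

[12] Casteras J.-B., Holopainen I., Ripoll J., Convexity at infinity in Cartan–Hadamard manifolds and applications to the asymptotic Dirichlet and Plateau problems, arXiv:1507.07311

[13] Croke C. B., Rigidity for surfaces of non-positive curvature, *Comment. Math. Helv.*, **65**, (1990), 150–169

[14] Farrell F. T., Jones L. E., Negatively curved manifolds with exotic smooth structures, *J. Amer. Math. Soc.*, **2**, (1989), 899–908

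[15] Freedman M., Hass J., Scott P., Least area incompressible surfaces in 3-manifolds, *Invent. Math.*, **71**, (1983), 609–642

[16] Freivogel B., Jefferson R., Kabir L., Mosk B., Yang I-S., Casting shadows on holographic reconstruction, arXiv:1412.5175

[17] Gromov M., Foliated Plateau problem, part I: minimal varieties, *Geom. Funct. Anal.*, **1**, (1991), 14–79

[18] Guillarmou C., Lefeuvre T., The marked length spectrum of Anosov manifolds, *Ann. Math.*, **190**, (2019), 321–344

[19] Holopainen I., Ripoll J., Nonsolvability of the asymptotic Dirichlet problem for some quasilinear elliptic PDEs on Hadamard manifolds, *Rev. Mat. Iberoam.*, **31**, (2015), 1107–1129

[20] Kahn J., Marković V., Immersing almost geodesic surfaces in a closed hyperbolic three manifold, *Ann. Math.*, **175**, (2012), 1127–1190

[21] Katok A., Bernoulli diffeomorphisms on surfaces, *Ann. Math.*, **110**, (1979), 529–547

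[22] Labourie F., Un lemme de Morse pour les surfaces convexes, *Invent. Math.*, **141**, (2000), 239–297

[23] Lang U., The asymptotic Plateau problem in Gromov hyperbolic manifolds, *Calc. Var. PDEs*, **16**, (2003), 31–46

[24] Lowe B., Deformations of totally geodesic foliations and minimal surfaces in negatively curved 3-manifolds, *Geom. Funct. Anal.*, **31**, (2021), 895–929

[25] Lowe B., Marques F. C., Neves A., Counting minimal Lagrangians via Mirzakhani functions, arXiv:2605.04614

[26] Meeks W. H., Yau S.-T., The classical Plateau problem and the topology of three-dimensional manifolds, *Topology*, **21**, (1982), 409–442

[27] Otal J.-P., Le spectre marqué des longueurs des surfaces à courbure négative, *Ann. Math.*, **131**, (1990), 151–162

[28] Ripoll J., Tomi F., Complete minimal discs in Hadamard manifolds, arXiv:1409.0138

[29] Schoen R., Estimates for stable minimal surfaces in three dimensional manifolds, in *Seminar on Minimal Submanifolds*, Ann. Math. Stud., **103**, (1983), 111–126

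[30] Schoen R., Yau S.-T., Existence of incompressible minimal surfaces and the topology of three dimensional manifolds with non-negative scalar curvature, *Ann. Math.*, **110**, (1979), 127–142

[31] Simon L., *Lectures on Geometric Measure Theory*, Proc. Centre Math. Anal., **3**, Australian National University, (1983)

[32] Smith G., On the asymptotic Plateau problem in Cartan–Hadamard manifolds, arXiv:2107.14670

[33] White B., The maximum principle for minimal varieties of arbitrary codimension, *Comm. Anal. Geom.*, **18**, (2010), 421–432
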